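\documentclass[english]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\adj}{\operatorname{adj}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Iw}{\mathrm{Iw}}
\newcommand{\Art}{\mathrm{Art}}
\newcommand{\RG}{\mathrm{R}\Gamma}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\rbar}{\overline{r}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
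\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corr}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\numberwithin{equation}{section}

\title{Plectic symmetry for compact quaternionic Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $B$ be a quaternion division algebra over a totally real field $F$, split at some real place.
Nekov\'a\v{r} and Scholl conjecture that the Galois action on the cohomology complex of a Shimura variety attached to $B$ extends canonically to the plectic reflex Galois group.
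We prove this, for the full plectic reflex group and with $\Z_p$-coefficients, for every $p\geq 5$ at which $F$, $B$, and the level are unramified.
For any odd $p$ and any level, we prove it away from the Hecke eigensystems induced from the quadratic subextension of $F(\zeta_p)/F$.
Eisenstein eigensystems are allowed.
The proof recovers the complex from its deformation over the punctured spectrum of a Taylor--Wiles power series ring, where inertia at the auxiliary primes separates the tensor factors.
\end{abstract}

\maketitle

\section{Introduction}

Fix an odd prime $p$ and a quaternion division algebra $B$ over a totally real number field $F$.
Let $\Sigma$ be the set of real places at which $B$ splits, and assume that $d=\#\Sigma$ is positive.
The Shimura varieties attached to $B^\times$ are projective of dimension $d$ over the reflex field $E$.
We write $X_K$ for the one of level $K$, base changed to $\Qbar$.
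A Hilbert eigenform $\pi$ of parallel weight two contributes to $H^d(X_K,\Qbar_p)$ a representation $W_\pi$ of $G_E$ which, up to semisimplification, is the tensor induction $\rho_\pi^{\otimes\Sigma}$ of the two-dimensional representation $\rho_\pi$ of $G_F$.
A much larger group acts on $\rho_\pi^{\otimes\Sigma}$, namely the stabilizer $\Gamma$ of $\Sigma$ in $\Aut_F(F\otimes\Qbar)$.
It contains a copy of $G_F$ for each element of $\Sigma$, as well as all permutations of $\Sigma$.
The plectic conjecture predicts that $\RG(X_K,\Qbar_p)$ lifts canonically from the derived category of $G_E$-modules to that of $\Gamma$-modules (\cite[Conjecture 6.1]{NS}; we follow the formulation in \cite{LH1}).

The analogues of this conjecture for shtukas and for local Shimura varieties are proved in \cite{LH1} and \cite{LH2}.
Over number fields, the work closest to ours concerns one prime at a time.
\cite{Nek} uses partial Frobenius operators to prove semisimplicity results for $W_\pi$, \cite{DHKZ} lifts cohomology complexes to the local plectic Weil group at a totally split prime, and \cite{JP} studies plectic symmetry at $p$ on locally analytic completed cohomology by means of partial Sen operators.

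There are two difficulties in the global problem.
If $\pi$ is a base change or has complex multiplication, then $W_\pi$ can be reducible, and the Galois action does not single out a plectic action.
Moreover, even when $W_\pi$ is irreducible its reduction need not be, and there is no evident reason for $\Gamma$ to preserve integral cohomology, still less to act on torsion classes or on the complex.
Our main result is the following (cf.~Corollary \ref{corr:good}).

\begin{thm}\label{thm:intro}
Suppose that $p\geq 5$ is unramified in $F$, that $B$ is split above $p$, and that $K=K^pK_p$ with $K_p$ maximal.
Then $\RG(X_K,\Z_p)$ lifts canonically from $D^b(G_E,\Z_p)$ to $D^b(\Gamma,\Z_p)$.
The lift is compatible with Hecke operators, and each $W_\pi$ which occurs becomes isomorphic to $\rho_\pi^{\otimes\Sigma}$ as a $\Gamma$-representation.
\end{thm}

Thus the conjecture holds integrally for every compact quaternionic Shimura variety and all but finitely many $p$.
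More generally, we obtain the same conclusion for $\RG(X_K,\Z_p)_\m$ for every odd $p$, every level, and every eigensystem $\m$ whose semisimple Galois representation $\rbar$ is not isomorphic to its twist by the quadratic character of $\mathrm{Gal}(F(\zeta_p)/F)$ (see Theorem \ref{thm:main}).
The word ``canonical'' has a precise meaning here: on the tower of all levels, the lift with the stated effect on the $W_\pi$ is unique up to a contractible space of choices.

\begin{corr}\label{corr:intro}
If $\rbar|_{G_{F(\zeta_p)}}$ is absolutely irreducible, then for all $K$ and $i$ the $G_E$-representation $H^i(X_K,\F_p)[\m]$ is a direct sum of copies of $\rbar^{\otimes\Sigma}$.
\end{corr}

For $d=1$ this is the theorem of \cite{BLR}.
We do not assume that $\rbar^{\otimes\Sigma}|_{G_E}$ is irreducible, or even semisimple.

\begin{remark}
We do not treat $p=2$ or the eigensystems excluded above.
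Nor do we address the further expectations in \cite{NS} about functoriality in the Shimura datum and about geometric partial Frobenius maps.
\end{remark}

The idea of the proof is to add $q=2d+2$ Taylor--Wiles variables $y_1,\dots,y_q$.
Once some $y_j$ is inverted, cohomology is concentrated in degree $d$, and inertia at an auxiliary prime acts nontrivially on a single tensor factor.
This expresses the elements of $G_F^\Sigma$ in terms of Galois and Hecke operators.
Permutations can be so expressed only away from the locus of reducible representations, and we show, using global units, that this locus has codimension at least two.
Since $q$ is large compared with the length of the complex, a Hartogs argument extends all these operators to the origin.
The same argument shows that the tower has no negative self-extensions, so that an action up to homotopy lifts uniquely to a coherent one.

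The paper is organized as follows.
In Section \ref{sec:aux}, we bound the cohomology outside the middle degree, uniformly in the auxiliary level.
In Section \ref{sec:end}, we prove the Hartogs property and the resulting rigidity of the tower.
Section \ref{sec:plectic} contains the construction of the plectic operators.
The results stated above are deduced in Section \ref{sec:app}.

\subsection{Acknowledgments}
We use the auxiliary primes of \cite{TW}, the patching of complexes from \cite{CG}, and the ultrafilter formalism of \cite{Sch}, although no deformation ring appears and the ranks of our complexes are not bounded.
Proposition \ref{prop:vanishing} follows the pattern of the vanishing theorems of \cite{CS,CT}, in that only the ordinary locus contributes.
Bounding a reducible locus by class field theory goes back to \cite{SW}.
The principle that objects without negative self-extensions can be glued is due to \cite[\S 3.2]{BBD}.

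\subsection{Notation}\label{sec:notation}
We fix $F\subset\Qbar\subset\C$ and an isomorphism $\C\cong\Qbar_p$.
For a finite place $v$ of $F$, we write $k_v$ for the residue field and $I_v\subset G_v$ for inertia and decomposition groups.
For each $\tau:F\to\Qbar$, choose $s_\tau\in G_\Q$ extending $\tau$.
This identifies $\Aut_F(F\otimes\Qbar)$ with the wreath product of $G_F$ by the permutations of $\Hom(F,\Qbar)$.
An element $\gamma\in G_\Q$ has components $s_{\gamma\tau}^{-1}\gamma s_\tau$ and permutation $\tau\mapsto\gamma\tau$.
We have
\[
\Gamma=(G_F^\Sigma\rtimes\mathfrak{S}_\Sigma)\times(G_F^{\Sigma^c}\rtimes\mathfrak{S}_{\Sigma^c}),\qquad G_E=\Gamma\cap G_\Q .
\]
If $\rho$ is a representation of $G_F$, then $\Gamma$ acts on $\rho^{\otimes\Sigma}$ through its first factor.
We define $D^b(\Gamma,\Z_p)$ as the limit over $n$ of the derived $\infty$-categories of bounded complexes of finite discrete $\Z/p^n[\Gamma]$-modules which are perfect over $\Z/p^n$, and similarly for $G_E$.

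Let $G=\operatorname{Res}_{F/\Q}B^\times$.
Compact open subgroups $K\subset G(\bA_f)$ are assumed to be sufficiently small.
Thus, for $K'$ open and normal in $K$, the cover $X_{K'}\to X_K$ is \'etale with group $K/K'(F^\times\cap K)$.
A \emph{coefficient module} for $K$ is a finite abelian $p$-group with a smooth action of $K$ which is trivial on $F^\times\cap K$.
It defines a local system on $X_K$.

Let $\Pi$ be the set of infinite-dimensional automorphic representations of $G(\bA)$ which are cohomological for trivial coefficients.
Each $\pi\in\Pi$ has an irreducible Galois representation $\rho_\pi:G_F\to\GL_2(\Qbar_p)$.
With the appropriate normalization, the following facts hold.
\begin{enumerate}[(A)]
\item\label{factA} We have $\varinjlim_K H^d(X_K,\Qbar_p)=H_{\mathrm{char}}\oplus\bigoplus_{\pi\in\Pi}H_\pi$, where $G(\bA_f)$ acts on $H_{\mathrm{char}}$ through the reduced norm and $H_\pi=\pi_f\otimes W_\pi$.
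The $G_E$-representations $W_\pi$ and $\rho_\pi^{\otimes\Sigma}$ have the same semisimplification (\cite{BL,Rei}; see also \cite{Nek,KSZ}).
\item\label{factB} The representation $\rho_\pi$ is potentially semistable above $p$, with Hodge--Tate weights $0$ and $1$ for a suitable sign convention.
At every finite place it is compatible with the local Langlands correspondence (\cite{Car2,Tay,Ski}).
\end{enumerate}

For a finite set of places $S$, let $\bT^S$ be the spherical Hecke algebra over $\Z_p$ away from $S$.
An \emph{eigensystem} $\m$ is a maximal ideal of some $\bT^S$ with finite residue field, two such ideals being identified if they agree after enlarging $S$.
Hecke idempotents decompose $\RG(X_K,V)$ into finitely many Galois stable summands
\[
C(K,V):=\RG(X_K,V)_\m,
\]
compatibly with change of $K$ and $V$.
We fix $\m$ from now on, and write $\Pi_\m$ for the set of $\pi\in\Pi$ whose Hecke eigenvalues reduce to $\m$.

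\section{Auxiliary level structures}\label{sec:aux}

In this section, we show that diamond operators act unipotently, with bounded exponent, outside the middle degree.
If $B$ is split at $v$, we write $\Iw_v\subset\GL_2(\cO_v)$ for the upper triangular Iwahori subgroup.
We view a character $\chi_v$ of $k_v^\times$ as the character $(x_{ab})\mapsto\chi_v(x_{11}/x_{22})$ of $\Iw_v$.

\begin{prop}\label{prop:vanishing}
Let $\ell\neq p$ be a prime which splits completely in $F$ and above which $B$ is split.
Let $K=K^\ell\prod_{v|\ell}\Iw_v$, let $V$ be a coefficient module for $K$, and let $\delta$ be an automorphism of the $K$-module $V$ of $p$-power order.
Suppose that each $\Iw_v$ acts on $V$ through a surjection $\chi_v:k_v^\times\to\langle\delta\rangle$.
Then $(\delta-1)^{d^2}$ kills $H^i(X_K,V)$ for $i<d$.
\end{prop}
\begin{proof}
We may assume that $\delta\neq 1$, so that $\ell$ is odd.
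Let $B^1$ be the group of elements of reduced norm one, and let $\mathbf{H}$ be the upper half plane.
A component of $X_K(\C)$ is $\Theta\backslash\mathbf{H}^d$, where $\Theta$ is the image modulo the center of $B^\times_+\cap gKg^{-1}$.
By weak approximation we can take $g_\ell=1$.
Let $U\subset B^1(\bA_f^\ell)\cap gK^\ell g^{-1}$ be a small open subgroup which is normal in $gK^\ell g^{-1}$ and acts trivially on $V$.
Then $\Theta'=B^1\cap U\prod_v\Iw_v$ is normal of finite index in $\Theta$.
By the Hochschild--Serre spectral sequence, it suffices to show that $(\delta-1)^d$ kills $H^i(\Theta',V)$ for $i<d$.

Choose an imaginary quadratic field in which $\ell$ splits.
It gives rise to a PEL datum for a unitary similitude group $G'$ with derived group $B^1$ and connected symmetric domain $\mathbf{H}^d$ (\cite[\S 6]{Del}, \cite{Car1}, \cite[\S 3]{TX}).
At small level, the arithmetic subgroups of $G'(\Q)_+$ lie in $B^1$, since their similitude factors and determinants are roots of unity.
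Hence $\Theta'\backslash\mathbf{H}^d$ is a component of a Shimura variety for $G'$ with Iwahori level at $\ell$.

At hyperspecial level, this Shimura variety has a smooth model over $W=W(\overline{\F}_\ell)$, which is projective by \cite[Corollary 4.1.7]{MP}.
The $\ell$-divisible group of the universal abelian scheme is $\bigoplus_{v|\ell}(\cG_v\oplus\cG_v^\vee)^2$, where $\cG_v$ has height two.
It has dimension one for $d$ of the places $v$ and is \'etale for the others.
Let $Y$ be the finite cover classifying subgroups $C_v\subset\cG_v[\ell]$ of order $\ell$.
This is a proper model at Iwahori level.
By \cite{TO}, we have locally $C_v=\Spec\cO[T]/(T^\ell-a_vT)$ with $a_vb_v=\ell$.
The generators of $C_v$ form the $k_v^\times$-torsor $T^{\ell-1}=a_v$ on the generic fiber.
Using these torsors and the characters $\chi_v^2$ we obtain from $V$ a local system on the generic fiber.
As $x_{11}x_{22}\equiv 1$ on $\Theta'$, its cohomology contains $H^i(\Theta',V)$ as a direct summand.
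Let $\Psi$ be its complex of nearby cycles on the special fiber $Y_s$.

Let $x\in Y_s$ be a closed point, and let $J$ be the set of $v$ for which $\cG_v$ is supersingular at $x$.
If $v\notin J$, then $a_v$ or $b_v$ is a unit at $x$.
The torsor for $v$ is then trivial \'etale locally at $x$, after a finite extension of $W$.
By Serre--Tate theory, the completed local ring of $Y$ at $x$ is a completed tensor product of $d$ completed local rings of modular curves of level $\Gamma_0(\ell)$.
By \cite{DR}, the factors with $v\notin J$ are formally smooth, and those with $v\in J$ are isomorphic to $W[[a,b]]/(ab-\ell)$.
In the latter case we can take $(a,b)=(a_v,b_v)$, as this ring is factorial and $a_v$, $b_v$ are not units.
So the functions $(a_v,b_v)_{v\in J}$ define a map to a product of nodes which is smooth at $x$.
The computation of tame nearby cycles for a node and the K\"unneth formula \cite[Th\'eor\`eme 4.7]{Ill} give
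\[
\Psi_x\cong\RG\Big(\prod_{v\in J}\widehat{\Z}^{(\ell)}(1),V\Big),
\]
where the factor indexed by $v$ acts through $\chi_v^2$.
Since $p$ is odd, $\chi_v^2$ is onto $\langle\delta\rangle$.
An abelian group acts trivially on its own cohomology, so $\delta$ acts trivially on the cohomology sheaves of $\Psi$ along the nonordinary locus $Y^{\mathrm{no}}$.
On the ordinary locus $Y^{\mathrm{ord}}$, the complex $\Psi$ is a local system in degree $0$.

Now $Y^{\mathrm{ord}}$ is smooth of dimension $d$.
It is affine, being the nonvanishing locus of the Hasse invariant, a section of an ample line bundle.
Thus $H^i_c(Y^{\mathrm{ord}},\Psi)=0$ for $i<d$, and in this range $H^i(Y_s,\Psi)$ injects into $H^i(Y^{\mathrm{no}},\Psi)$.
At most $d$ cohomology sheaves contribute to the latter group, so it is killed by $(\delta-1)^d$.
We conclude by proper base change.
\end{proof}

Fix $K$, an open normal subgroup $K'$, and an integer $n\geq1$.
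Let $A=\Z/p^n$, let $D$ be the Galois group of $X_{K'}\to X_K$, and let $\Lambda=A[D]$.
Let $S$ be the set of places of $F$ above a finite set of rational primes containing $p$, outside which $F$, $B$, and $K'$ are unramified.
Put $q=2d+2$.
Let $\Delta_N=(\Z/p^N)^q$, written multiplicatively with basis $\delta_1,\dots,\delta_q$.
Put $y_j=\delta_j-1$, $R_N=A[\Delta_N]$, and $\fa=(y_1,\dots,y_q)$.

\begin{defin}\label{defin:datum}
An \emph{auxiliary datum of level $N$} consists of disjoint finite sets $Q_1,\dots,Q_q$ of places outside $S$ and of surjections $\chi_v:k_v^\times\to\langle\delta_j\rangle$ for $v\in Q_j$.
We require that each $Q_j$ contain all the places above some prime $\ell_j$ which splits completely in $F$.
\end{defin}

Such data exist for every $N$.
Given one, let $Q=\bigcup_jQ_j$ and let $K_0(Q)\subset K$ be the subgroup with Iwahori level at $Q$.
The $\chi_v$ define a cover $X_N\to X_{K_0(Q)}$ with group $D\times\Delta_N$.
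Let $\Pi_N\subset\Pi_\m$ be the finite set of representations occurring in $H^d(X_N,\Qbar_p)_\m$, and let
\[
C_N=\RG(X_N,A)_\m=C(K_0(Q),\Lambda[\Delta_N]).
\]
We represent $C_N$ by a complex of finite projective $\Lambda[\Delta_N]$-modules in degrees $[0,2d]$.
The index of $K_0(Q)$ in $K$ is congruent to $2^{\#Q}$ modulo $p$.
Restriction and corestriction therefore exhibit $C(K,\Lambda)$ as a direct summand of $C_N/\fa=C(K_0(Q),\Lambda)$.
Note also that $\delta_j$ is the image of an element of $\Iw_v$ of determinant one, so that
\begin{equation}\label{eqn:cuspidal}
y_jH^d(X_N,\Qbar_p)_\m\subset\bigoplus_{\pi\in\Pi_N}H_\pi .
\end{equation}

\begin{corr}\label{corr:negligible}
For every $j$, the element $y_j^{d^2}$ kills
\begin{enumerate}
\item $H^i(C_N\otimes_{R_N}V)$, for $i<d$ and every finite $R_N$-module $V$;
\item $H^i(C_N)$, for $i>d$; and
\item the torsion in $H^d(X_N,\Z_p)$ and the cokernel of $H^d(X_N,\Z_p)\to H^d(X_N,A)$.
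\end{enumerate}
\end{corr}
\begin{proof}
For (1), apply Proposition \ref{prop:vanishing} to $\ell_j$ and $\Lambda\otimes_AV$.
The same proposition and Poincar\'e duality show that $y_j^{d^2}$ kills $H^i(X_N,\Z/p^k)$ for all $k$ and all $i\neq d$.
This gives (2).
It also gives (3), since the torsion is a quotient of some $H^{d-1}(X_N,\Z/p^k)$ and the cokernel embeds in $H^{d+1}(X_N,\Z_p)$.
\end{proof}

\section{Endomorphisms of the cohomology complex}\label{sec:end}

In this section, we patch the endomorphism complexes of the $C_N$ and show that endomorphisms of the tower are detected in characteristic zero.
No assumption is made on $\m$.

Let $\cH_N=\Hom^\bullet_{\Lambda[\Delta_N]}(C_N,C_N)$.
It is a differential graded algebra whose terms are finite free $R_N$-modules in degrees $[-2d,2d]$.

\begin{lem}\label{lem:hom}
There is an integer $c$, depending only on $d$, such that the following hold for every $j$.
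\begin{enumerate}
\item The element $y_j^c$ kills $H^i(\cH_N\otimes_{R_N}V)$ for $i<0$ and every finite $R_N$-module $V$.
\item Let $\varphi\in H^0(\cH_N)$.
Suppose that its action on $H^d(C_N)$ is compatible with a $\Delta_N$-equivariant endomorphism of $H^d(X_N,\Z_p)_\m$ which vanishes on $y_jH^d(X_N,\Qbar_p)_\m$.
Then $y_j^c\varphi=0$.
\end{enumerate}
\end{lem}
\begin{proof}
We have $\cH_N\otimes V=\RHom(C_N,C_N\otimes V)$.
If a central element kills the cohomology of a complex concentrated in $k$ consecutive degrees, then its $k$-th power acts as zero in the derived category.
So by Corollary \ref{corr:negligible}, the map
\[
\RHom(C_N,C_N\otimes V)\to\RHom\big(\tau_{\leq d}C_N,\tau_{\geq d}(C_N\otimes V)\big)
\]
has kernel and cokernel on cohomology killed by a power of $y_j$ depending only on $d$.
The target has no negative cohomology, which gives (1).
For $V=R_N$, its $H^0$ is $\End(H^d(C_N))$.
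Under the hypothesis of (2), $y_j^{2d^2+1}\varphi$ is zero on $H^d(C_N)$ by Corollary \ref{corr:negligible}(3).
\end{proof}

Now choose an auxiliary datum of level $N$ for each $N\geq1$, and a nonprincipal ultrafilter $\cU$.
The words ``almost all $N$'' refer to $\cU$, and $\prod_\cU$ denotes an ultraproduct.
Let $R=A[[y_1,\dots,y_q]]$, a Cohen--Macaulay local ring of dimension $q$.
For each $k$ we have $R_N/\fa^k=R/\fa^k$ for large $N$.
As this ring is finite, there is a natural homomorphism $\prod_\cU R_N\to R$.
Define
\[
\cH=\varprojlim_k\ \prod\nolimits_\cU\cH_N/\fa^k .
\]
This is a differential graded $R$-algebra in degrees $[-2d,2d]$.
The terms of $\prod_\cU\cH_N/\fa^k$ are flat over $R/\fa^k$.
Hence by \cite[Tag 0912]{Stacks} the terms of $\cH$ are flat over $R$, and
\begin{equation}\label{eqn:limit}
\cH\otimes_RV=\varprojlim_k\ \prod\nolimits_\cU\cH_N\otimes_{R_N}V/\fa^kV
\end{equation}
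for every finitely generated $R$-module $V$.
There are homomorphisms of graded rings
\begin{equation}\label{eqn:special}
\prod\nolimits_\cU H^*(\cH_N)\longrightarrow H^*(\cH)\longrightarrow\prod\nolimits_\cU H^*(\cH_N/\fa),
\end{equation}
whose composite is reduction modulo $\fa$.
The first is compatible with $\prod_\cU R_N\to R$.

The following proposition is the Hartogs property mentioned in the introduction.

\begin{prop}\label{prop:hartogs}
We have $H^i(\cH)=0$ for $i<0$.
If $Z\subset\Spec R$ is closed of codimension at least two, then every section over $\Spec R\setminus Z$ of the quasi-coherent sheaf attached to $H^0(\cH)$ comes from a unique element of $H^0(\cH)$.
\end{prop}
\begin{proof}
By (\ref{eqn:limit}), Lemma \ref{lem:hom}(1), and the Milnor exact sequence, $y_j^{2c}$ kills $H^i(\cH\otimes_RV)$ for $i<0$ and $V$ finitely generated.
Passing to direct limits, the same holds for every $R$-module $V$.
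Thus $\cH\otimes_RV$ has no negative cohomology on the punctured spectrum $U_0=\Spec R\setminus V(\fa)$.

We may assume that $Z$ is nonempty, so that $U=\Spec R\setminus Z$ lies in $U_0$.
Since $R$ is Cohen--Macaulay, the bounded complex $P=\RG_Z(R)$ has cohomology in degrees at least $2$.
We have $\RG_Z(\cH)=\cH\otimes_RP$, and there is an exact triangle
\[
\cH\otimes_RH^q_\fa(R)[-q]\longrightarrow\RG_Z(\cH)\longrightarrow\RG(U_0,\cH\otimes_RP).
\]
The first term lies in degrees at least $q-2d=2$.
By the previous paragraph, the cohomology of the last term does too.
Hence $H^i(\cH)=H^i(U,\cH)$ for $i\leq0$.
Both claims follow, as $\cH$ has no negative cohomology sheaves on $U$.
\end{proof}

We now let $K'$ and $n$ vary.
Define
\[
\cE^i(K)=\varprojlim_{K',n}\Hom_{D(\Lambda)}\big(C(K,\Lambda),C(K,\Lambda)[i]\big),
\]
where the transition maps are given by extension of scalars.
Then $\cE(K):=\cE^0(K)$ is a profinite ring.
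Since $C(K,V)=C(K,\Lambda)\otimes^{\mathrm{L}}_\Lambda V$ for a $\Lambda$-module $V$, this ring acts on all the complexes $C(K,V)$, functorially in $V$.
By Shapiro's lemma it acts on the $C_N$ and on the groups $H^d(X_{K_1},\Z_p)_\m$ for $K_1\subset K$ open, compatibly with restriction and corestriction.
In particular, an element of $\cE(K)$ can be applied to vectors of $H_\pi$ for $\pi\in\Pi_\m$.

\begin{defin}
A subset $\Pi'\subset\Pi_\m$ is \emph{dense} if for all $K$, $K'$, and $N$ there is an auxiliary datum of level $N$ such that $y_jH^d(X_N,\Qbar_p)_\m\subset\bigoplus_{\pi\in\Pi'}H_\pi$ for all $j$.
\end{defin}

\begin{thm}\label{thm:rigid}
\begin{enumerate}
\item We have $\cE^i(K)=0$ for $i<0$.
\item If $\Pi'$ is dense, an element of $\cE(K)$ which kills $H_\pi$ for all $\pi\in\Pi'$ is zero.
\item If $C(K,\Lambda)\neq0$, then for any sequence of auxiliary data, $\Pi_N$ is nonempty for some $N$.
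\end{enumerate}
\end{thm}
\begin{proof}
Let $\varphi$ be an element as in (1) or (2), and fix $\Lambda$.
In case (2), choose the auxiliary data provided by density.
Then $\varphi$ defines a class in $H^i(\cH_N)$ for each $N$, and hence a class in $H^i(\cH)$.
This class is zero by Proposition \ref{prop:hartogs}: in case (2) it vanishes on $U_0$ by Lemma \ref{lem:hom}(2).
By (\ref{eqn:special}), $\varphi$ acts as zero on $C_N/\fa$ for almost all $N$, and therefore on its summand $C(K,\Lambda)$.
If every $\Pi_N$ is empty, then by (\ref{eqn:cuspidal}) the same argument applies to the identity.
This gives (3).
\end{proof}

Choose a cofinal sequence of rings $\Lambda_m$, and put $C_{(m)}=C(K,\Lambda_m)$.
Let $\Omega$ be a profinite group.
An \emph{action of $\Omega$ on the tower} consists of a lift of each $C_{(m)}$ to the bounded derived $\infty$-category of finite discrete $\Lambda_m[\Omega]$-modules, together with lifts of the equivalences $C_{(m+1)}\otimes^{\mathrm{L}}\Lambda_m\simeq C_{(m)}$.
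Such an action makes every $C(K,V)$ a complex of $\Omega$-modules, and it lifts $\RG(X_K,\Z_p)_\m$ to $D^b(\Omega,\Z_p)$.
\'Etale cohomology provides an action of $G_E$ on the tower.

\begin{corr}\label{corr:coherent}
The space of actions of $\Omega$ on the tower is equivalent to the discrete set of continuous homomorphisms $\Omega\to\cE(K)^\times$, functorially in $\Omega$.
\end{corr}
\begin{proof}
Let $\mathcal{X}_m$ be the classifying space of the automorphisms of $C_{(m)}$ in the $\infty$-category of perfect $\Lambda_m$-complexes.
It is pointed and connected, with $\pi_1=\Aut(C_{(m)})$ and $\pi_k=\Hom(C_{(m)},C_{(m)}[1-k])$ for $k\geq2$.
These groups are finite, and they vanish for $k>2d+1$.

For $\Omega'$ open and normal in $\Omega$, lifts of $C_{(m)}$ to a complex of $\Lambda_m[\Omega/\Omega']$-modules are the same as pointed maps $B(\Omega/\Omega')\to\mathcal{X}_m$.
The bounded derived category of finite discrete $\Lambda_m[\Omega]$-modules is the filtered colimit of those for the groups $\Omega/\Omega'$.
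So an action on the tower is a pointed map of profinite spaces $B\Omega\to(\mathcal{X}_m)_m$.
By Theorem \ref{thm:rigid}(1), the target has fundamental group $\cE(K)^\times$ and no higher homotopy groups.
By Whitehead's theorem for profinite spaces \cite[Theorem E.3.1.6]{SAG}, it is equivalent to $B(\cE(K)^\times)$.
\end{proof}

\section{The plectic algebra}\label{sec:plectic}

In this section, we construct a continuous homomorphism $\Gamma\to\cE(K)^\times$.
By Theorem \ref{thm:rigid}(3), we may assume that $\Pi_\m$ is nonempty.
Let $\rbar$ be the semisimplified reduction of $\rho_\pi$ for some $\pi\in\Pi_\m$.
Up to automorphisms of $\overline{\F}_p$, it depends only on $\m$.

\begin{defin}\label{defin:admissible}
Let $\varepsilon$ be the character of order two of $\mathrm{Gal}(F(\zeta_p)/F)$.
We say that $\m$ is \emph{admissible} if $\rbar\otimes\varepsilon\not\cong\rbar$.
\end{defin}

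For irreducible $\rbar$ this is implied by the usual Taylor--Wiles hypothesis.
For $\rbar=\psi_1\oplus\psi_2$ it says that $\psi_1/\psi_2\neq\varepsilon$.
Throughout this section, $\m$ is admissible.

For $g\in G_F$, let $t(g)=(\tr\rho_\pi(g))_{\pi\in\Pi_\m}$.
Let $\cT\subset\prod_{\pi\in\Pi_\m}\Qbar_p$ be the closed $\Z_p$-subalgebra generated by the $t(g)$.
It is a profinite local ring containing the determinants, and $t(g)$ is a unit if and only if $\tr\rbar(g)\neq0$.
Let
\[
\cB\subset\cA\subset\prod_{\pi\in\Pi_\m}\End(\rho_\pi^{\otimes\Sigma})
\]
be the closed $\cT$-subalgebras generated by $G_E$ and by $\Gamma$ respectively.
Both are compact.
The trace of an element of $\Gamma$ is a product of values of $t$, so the trace maps $\cA$ to $\cT$.
Let $\Pi^\circ$ be the set of $\pi\in\Pi_\m$ for which $\rho_\pi^{\otimes\Sigma}|_{G_E}$ is irreducible.
For such $\pi$, fact (\ref{factA}) gives a $G_E$-isomorphism $W_\pi\cong\rho_\pi^{\otimes\Sigma}$, unique up to a scalar.
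Thus $\cA$ acts canonically on $H_\pi$.

We will use two identities in a matrix algebra of dimension $k$.
Let $g_1,\dots,g_k$ be any elements, and let $\mathsf{G}=(\tr(g_ag_b))_{a,b}$.
Let $x$ be another element, and let $\iota$ be the operator exchanging the factors in the tensor square of the standard representation.
Then
\begin{align}
\det(\mathsf{G})\,x&=\sum_{a,b}\adj(\mathsf{G})_{ab}\tr(xg_a)\,g_b,\label{eqn:gram}\\
\det(\mathsf{G})\,\iota&=\sum_{a,b}\adj(\mathsf{G})_{ab}\,g_a\otimes g_b.\label{eqn:swap}
\end{align}
When the $g_a$ form a basis, these are the expansions in dual bases for the trace form.
The general case follows by Zariski density.

We now choose the auxiliary data more carefully.
Fix $K$, $K'$, and $n$, and enlarge $S$ so that $\rbar$ is unramified outside $S$.
Let $\cN$ be the subgroup of $G_F$ generated by the elements $h$ with $\tr\rbar(h)\neq0$.
It is normal and contains $\ker\rbar$.
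If $\tr\rbar(g)=0$, then $\tr\rbar(g^2)=-2\det\rbar(g)\neq0$, so $G_F/\cN$ has exponent at most two.
Twisting by a character of $G_F/\cN$ preserves $\rbar$.
By admissibility, $G_{F(\zeta_{p^N})}$ therefore surjects onto $G_F/\cN$.

If $[F:\Q]\geq3$, we also fix units $u_1,u_2\in\cO_F^\times$ which are independent modulo $p$-th powers.
They remain independent in $F(\zeta_{p^N})$, because this field is abelian over $F$ and $\zeta_p\notin F$.
By the Chebotarev density theorem, we can choose for each $N$ an auxiliary datum with
\[
Q_j=\{v\mid\ell_j\}\cup\{w_{j,\nu}:\nu\in G_F/\cN\}
\]
which satisfies the following conditions:
\begin{enumerate}[(i)]
\item\label{cond1} the place $w_{j,\nu}$ has degree one over $\Q$, and its Frobenius lies in $\nu$;
\item\label{cond2} the primes $\ell_j$ and the primes below the $w_{j,\nu}$ are all distinct; and
\item\label{cond3} if $[F:\Q]\geq3$ and $i\in\{1,2\}$, then $u_i$ is a $p$-th power modulo $v\in Q$ if and only if $v\neq w_{i,1}$.
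\end{enumerate}
The cardinality of $Q$ is independent of $N$, and we index the sets $Q$ by a fixed set.
We write $\cT_N$, $\cB_N$, and $\cA_N$ for the images of $\cT$, $\cB$, and $\cA$ in the products over $\Pi_N$.
Let $\cM_N$ be the $\cT_N$-span of $G_F$ in $\prod_{\pi\in\Pi_N}\End(\rho_\pi)$.
These four algebras are finite and free over $\Z_p$.

Let $v\in Q_j$, and view $\chi_v$ as a character of $I_v$ by class field theory.
Suppose that a character $\xi$ of $\Delta_N$ occurs in the $\pi$-part of $H^d(X_N,\Qbar_p)_\m$.
By (\ref{factB}), for $\sigma\in I_v$ we have
\begin{equation}\label{eqn:inertia}
\tr\rho_\pi(\sigma)=\xi\chi_v(\sigma)+\xi\chi_v(\sigma)^{-1},\qquad\det\rho_\pi(\sigma)=1.
\end{equation}
If $\xi(\delta_j)\neq1$, then $\pi_v$ is a ramified principal series and $\rho_\pi|_{G_v}$ is a sum of two characters.
Choose $\sigma\in I_v$ with $\chi_v(\sigma)=\delta_j$, and put $e_j=t(\sigma)^2-4\in\cT_N$.
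Its value at $\pi$ is $(\xi(\delta_j)-\xi(\delta_j)^{-1})^2$.
It is thus independent of $v$ and $\sigma$, and it vanishes at $\pi$ if and only if $\xi(\delta_j)=1$.

\begin{lem}\label{lem:base}
There is an integer $c_1$, independent of $N$, such that $e_j^{c_1}\gamma\in\cB_N$ for all $j$ and all $\gamma\in G_F^\Sigma$.
In particular, $\Pi^\circ$ is dense.
\end{lem}
\begin{proof}
Fix $\tau\in\Sigma$.
For $x\in\cM_N$, let $x^{(\tau)}$ act by $x$ on the factor $\tau$ and by the identity on the other factors.
The elements $x$ with $x^{(\tau)}\in\cB_N$ form a $\cT_N$-subalgebra $\cM'$.

Let $w=w_{j,\nu}$, and let $\sigma\in G_F$ belong to the inertia group of a place $\overline{w}$ of $\Qbar$ above $w$.
We claim that $\sigma\in\cM'$.
The prime below $w$ is unramified in $F$, so $s_\tau\sigma s_\tau^{-1}$ fixes every embedding of $F$ and lies in $G_E$.
Its component at $\tau$ is $\sigma$.
Its component at $\tau'\neq\tau$ lies in the inertia group of $s_{\tau'}^{-1}s_\tau\overline{w}$.
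This place is not above $w$, because the decomposition group of $\overline{w}$ in $G_\Q$ is contained in $G_F$ by (\ref{cond1}), while $s_{\tau'}^{-1}s_\tau\notin G_F$.
By (\ref{cond2}), every $\rho_\pi$ with $\pi\in\Pi_N$ is unramified there.
This proves the claim.

Take $\sigma\in I_w$ with $\chi_w(\sigma)=\delta_j$, and put $x=\sigma-\sigma^{-1}$.
Then $x$ has trace zero, $x^2=e_j$, and all $G_F$-conjugates of $x$ lie in $\cM'$.
For $h\in G_F$, the Cayley--Hamilton theorem gives
\begin{align*}
t(h)\,[h,x]&=\det(h)\,(hxh^{-1}-h^{-1}xh),\\
2e_jh&=e_jt(h)+\tr(xh)\,x+x\,[x,h].
\end{align*}
If $\tr\rbar(h)\neq0$, the first identity shows that $[x,h]\in\cM'$, and the second that $e_jh\in\cM'$.
If $h\in G_w$, then $e_j[x,h]=0$, and the second identity shows that $e_j^2h\in\cM'$.
By (\ref{cond1}), every element of $G_F$ is a product of one element of some $G_{w_{j,\nu}}$ and at most $\#\rbar(G_F)$ elements with nonzero residual trace.
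So we can take $c_1=d(\#\rbar(G_F)+2)$.

If $\pi$ contributes to $y_jH^d(X_N,\Qbar_p)_\m$, then $e_j(\pi)\neq0$.
The span of $G_E$ in $\End(\rho_\pi^{\otimes\Sigma})$ then contains $G_F^\Sigma$, which acts irreducibly.
Hence $\pi\in\Pi^\circ$.
\end{proof}

Consider the pairs $(a,\varphi)\in\cA\times\cE(K)$ such that $\varphi$ acts as $a$ on $H_\pi$ for every $\pi\in\Pi^\circ$.
They form a closed subring, which injects into $\cA$ by Theorem \ref{thm:rigid}(2).
By compactness, it is the graph of a continuous homomorphism $\cA'\to\cE(K)$ defined on a closed subring $\cA'\subset\cA$.
Our goal is to show that $\cA'=\cA$.

\begin{lem}\label{lem:hecke}
We have $\cB\subset\cA'$.
An element $x\in\cT$ acts as a limit of Hecke operators, and it acts on $H_\pi$ by $x(\pi)$ for every $\pi\in\Pi_\m$.
\end{lem}
\begin{proof}
Clearly $G_E\subset\cA'$.
Let $x\in\cT$, and let $K_m\subset K$ be the level defining $\Lambda_m$.
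Only finitely many $\pi\in\Pi_\m$ have level $K_m$.
By the Chebotarev density theorem, there is a Hecke operator $x_m\in\bT^{S_m}$ which has eigenvalue $x(\pi)$ on each of them, where $S_m$ is any sufficiently large finite set.
It acts on $C_{(m')}$ for all $m'\leq m$.
By compactness, a subsequence converges to an element of $\cE(K)$, which acts on each $H_\pi$ by $x(\pi)$.
\end{proof}

It remains to deal with permutations.
Let $\fr\subset\cT$ be the ideal generated by the determinants $\det(t(g_ag_b))_{1\leq a,b\leq4}$ for $g_1,\dots,g_4\in G_F$, and let $\fr_N$ be its image in $\cT_N$.
By (\ref{eqn:swap}), the product of an element of $\fr$ and a transposition in $\mathfrak{S}_\Sigma$ lies in the $\cT$-span of $G_F^\Sigma$.
Lemma \ref{lem:base} therefore gives
\begin{equation}\label{eqn:denominator}
e_j^{c_1}\,\fr_N^d\,\cA_N\subset\cB_N .
\end{equation}

Suppose that $[F:\Q]\geq3$.
There is a polynomial $P$ with integer coefficients such that
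\[
P\big((T_v+T_v^{-1})_{v\in Q}\big)=\prod_{\eta\in\{\pm1\}^Q}\Big(\prod_{v\in Q}T_v^{\eta_v}-1\Big).
\]
Given $M\geq1$, choose $\sigma_{v,i}\in I_v$ lifting $\Art_v(u_i^M)$ for $v\in Q$ and $i\in\{1,2\}$, and put $z_i=P((t(\sigma_{v,i}))_v)\in\cT_N$.

\begin{lem}\label{lem:units}
There are positive integers $M$ and $c_2$ such that $z_i^{c_2}\in\fr_N+p\cT_N$ for $i\in\{1,2\}$ and almost all $N$.
\end{lem}
\begin{proof}
Let $G_N$ be the image of $G_F$ in $(\cM_N/p)^\times$.
It is a finite quotient unramified outside $S\cup Q$, and $t$ modulo $p$ factors through it.

Let $v\in S$.
For $\pi\in\bigcup_N\Pi_N$, the representations $\pi_v$ have bounded level, so they have finitely many inertial types.
By (\ref{factB}), the $\rho_\pi$ all become semistable over a single finite extension of $F_v$.
Hence there is an upper numbering ramification subgroup of $G_v$ with trivial image in every $G_N$.
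This is clear if $v\nmid p$.
If $v|p$, we apply the main theorem of \cite{CL} to $\cM_N/p$: a quotient, killed by $p$, of two lattices in a semistable representation with Hodge--Tate weights in $\{0,1\}$ is fixed by a ramification subgroup depending only on the local field.
By local class field theory, we can choose an even $M$ such that $\Art_v(u_i^M)$ is trivial in $G_N^{\mathrm{ab}}$ for all $v\in S$, all $i$, and all $N$.
Global reciprocity then shows that $\prod_{v\in Q}\sigma_{v,i}$ lies in the commutator subgroup of $G_N$.

The image of $\ker\rbar$ in $G_N$ is a $p$-group.
It is the Galois group of an extension of a fixed number field, unramified outside $S\cup Q$.
Since $\#Q$ is constant, class field theory bounds its number of generators, and hence that of $G_N$, independently of $N$.
By \cite{NiSe}, in a finite group with $k$ generators every element of the commutator subgroup is a product of a number of commutators depending only on $k$.
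So $\prod_v\sigma_{v,i}$ lies in the commutator subgroup of the abstract group $\prod_\cU G_N$.

Consider any homomorphism from $\prod_\cU\cT_N/(\fr_N,p)$ to an algebraically closed field.
It turns $t$ into a two-dimensional pseudocharacter of $\prod_\cU G_N$, which is the trace of a semisimple representation (\cite[Theorem 2.12]{Che}; recall that $p$ is odd).
The determinants generating $\fr$ vanish, so this representation does not span the matrix algebra.
It is therefore a sum of two characters $\alpha\oplus\beta$.
We have $\beta(\sigma_{v,i})=\alpha(\sigma_{v,i})^{-1}$ by (\ref{eqn:inertia}), and $\prod_v\alpha(\sigma_{v,i})=1$ by the previous paragraph.
Thus $z_i$ maps to zero.
It follows that $z_i$ is nilpotent in $\prod_\cU\cT_N/(\fr_N,p)$, as required.
\end{proof}

\begin{prop}\label{prop:denominators}
The action of $\cB$ on the complexes $C_N$ induces a homomorphism $\prod_\cU\cB_N\to H^0(\cH)$.
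There are finitely many elements $x_\lambda\in\prod_\cU\cT_N$ such that
\begin{enumerate}
\item $x_\lambda\prod_\cU\cA_N\subset\prod_\cU\cB_N$; and
\item the image of $x_\lambda$ in $H^0(\cH)$ is that of an element $f_\lambda\in R$, and the common zero locus of the $f_\lambda$ has codimension at least two in $\Spec R$.
\end{enumerate}
\end{prop}
\begin{proof}
By Lemma \ref{lem:hecke} and (\ref{eqn:special}), there is a homomorphism $\prod_\cU\cB\to H^0(\cH)$.
An element of $\cB$ with trivial image in $\cB_N$ kills $y_jH^d(X_N,\Qbar_p)_\m$ for all $j$, since only representations in $\Pi_N\cap\Pi^\circ$ contribute to this space.
By Lemma \ref{lem:hom}(2) and Proposition \ref{prop:hartogs}, a sequence of such elements has trivial image in $H^0(\cH)$.
This proves the first claim.
By (\ref{eqn:inertia}), the same argument shows that, for any sequence of elements $\sigma\in I_v$ with $v\in Q$, the sequences $t(\sigma)$ and $\chi_v(\sigma)+\chi_v(\sigma)^{-1}$ have the same image in $H^0(\cH)$.
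In particular, $e_j$ maps to $(\delta_j-\delta_j^{-1})^2\in y_j^2R^\times$.

If $[F:\Q]\leq2$, then $G_E$ surjects onto $\mathfrak{S}_\Sigma$.
By Lemma \ref{lem:base}, the elements $e_j^{c_1}$ then have the required properties.

Suppose that $[F:\Q]\geq3$.
By Lemma \ref{lem:units}, there are $r_i\in\prod_\cU\fr_N$ with $r_i\equiv z_i^{c_2}$ modulo $p$.
We take the elements
\[
x_{ij}=e_j^{c_1}r_i^{dp^n}\qquad(1\leq i\leq2,\ 1\leq j\leq q).
\]
They satisfy (1) by (\ref{eqn:denominator}).
Since $p^n$ kills $H^0(\cH)$, the element $r_i^{dp^n}$ has the same image there as a power of $z_i$.
Let $\Delta_\infty=\Z_p^q\subset R^\times$ be the closed subgroup generated by the $\delta_j$, and write $\chi_v(u_i)\in\Delta_\infty$ for the limit along $\cU$.
Then $z_i$ has the same image as
\[
\prod_{\eta\in\{\pm1\}^Q}(\delta_{i,\eta}^M-1)\in R,\qquad\text{where }\delta_{i,\eta}=\prod_{v\in Q}\chi_v(u_i)^{\eta_v}.
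\]
By (\ref{cond3}), $\delta_{i,\eta}$ and $\delta_i$ generate the same subgroup of $\Delta_\infty/\Delta_\infty^p$.
So for all $\eta$ and $\eta'$, the elements $\delta_{1,\eta}$ and $\delta_{2,\eta'}$ are part of a basis of $\Delta_\infty$.
Hence $\delta_{1,\eta}^M-1$ and $\delta_{2,\eta'}^M-1$ cut out a subset of codimension two.
The common zero locus in (2) is the union of these finitely many subsets and the closed point.
\end{proof}

The following is the main integrality theorem.

\begin{thm}\label{thm:algebra}
Suppose that $\m$ is admissible.
There is a unique ring homomorphism $\cA\to\cE(K)$ which induces the canonical action of $\cA$ on $H_\pi$ for every $\pi\in\Pi^\circ$.
It is continuous, and it extends the action of $G_E$.
\end{thm}
\begin{proof}
We must show that every $a\in\cA$ lies in $\cA'$.
Let $\mathcal{I}$ be the set of $x\in\cT$ such that $xa\in\cB$.
We first solve the equations
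\begin{equation}\label{eqn:solve}
\varphi\circ x=(xa)\qquad\text{for all }x\in\mathcal{I}
\end{equation}
for $\varphi\in\cE(K)$, where $x$ and $xa$ act through $\cB\to\cE(K)$.

Fix $\Lambda$, and use the notation of Proposition \ref{prop:denominators}.
Let $b_\lambda\in H^0(\cH)$ be the image of $x_\lambda a\in\prod_\cU\cB_N$.
We have $f_\mu b_\lambda=f_\lambda b_\mu$, so the sections $b_\lambda/f_\lambda$ glue over the complement of the common zero locus of the $f_\lambda$.
By Proposition \ref{prop:hartogs}, they come from an element $\theta\in H^0(\cH)$.
For $x\in\mathcal{I}$ we have $b_\lambda x=f_\lambda\cdot(xa)$.
The uniqueness in Proposition \ref{prop:hartogs} gives $\theta x=(xa)$.

By (\ref{eqn:special}), $\theta$ yields endomorphisms $\theta_N$ of $C_N/\fa$.
Compose them with the inclusion of and the projection to the summand $C(K,\Lambda)$, and take the limit along $\cU$ in the finite set $\End(C(K,\Lambda))$.
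The inclusion and the projection commute with $\cE(K)$, so this limit solves (\ref{eqn:solve}) on $C(K,\Lambda)$.
As $\Lambda$ varies, the sets of solutions form an inverse system of nonempty finite sets.
Hence there is a solution $\varphi\in\cE(K)$.

Now let $\pi\in\Pi^\circ$.
Choose $4^d$ elements of $G_E$ whose images form a basis of $\End(\rho_\pi^{\otimes\Sigma})$, and let $x\in\cT$ be the determinant of their Gram matrix for the trace form.
Then $x(\pi)\neq0$, and $x\in\mathcal{I}$ by (\ref{eqn:gram}).
Applying (\ref{eqn:solve}) to vectors of $H_\pi$ and dividing by $x(\pi)$, we find that $\varphi$ acts on $H_\pi$ as $a$.
\end{proof}

\section{Applications to cohomology}\label{sec:app}

In this section, we combine Corollary \ref{corr:coherent} and Theorem \ref{thm:algebra} to obtain the results of the introduction.

\begin{thm}\label{thm:main}
Let $p$ be odd, let $K$ be any sufficiently small level, and suppose that $\m$ is admissible.
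Then the action of $G_E$ on the tower extends to an action of $\Gamma$ with the following property: for every $\pi\in\Pi_\m$, the group $\Gamma$ acts on $H_\pi=\pi_f\otimes W_\pi$ through an action on $W_\pi$ isomorphic to $\rho_\pi^{\otimes\Sigma}$.
The space of such extensions is contractible, and they are compatible with change of level and with Hecke operators.
In particular, $\RG(X_K,\Z_p)_\m$ lifts canonically to $D^b(\Gamma,\Z_p)$.
\end{thm}
\begin{proof}
Theorem \ref{thm:algebra} gives a continuous homomorphism $\Gamma\to\cE(K)^\times$ extending that of $G_E$.
By Corollary \ref{corr:coherent}, it defines an action on the tower whose restriction to $G_E$ is canonically equivalent to the Galois action.

For $K_1\subset K$ open and $g\in G(\bA_f)$, there are natural maps $\cE(K)\to\cE(K_1)$ and $\cE(K)\to\cE(g^{-1}Kg)$.
The action of $\cA$ on $H_\pi$ for $\pi\in\Pi^\circ$ is independent of $K$ and commutes with $g$.
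By the uniqueness in Theorem \ref{thm:algebra}, these maps respect the homomorphisms from $\cA$.
By Corollary \ref{corr:coherent}, the corresponding identifications of towers are then $\Gamma$-equivariant in a unique way.
Hecke operators are composites of these identifications with maps induced by morphisms of coefficient modules, so they lift as well.

In particular, $\cA$ commutes with $G(\bA_f)$, so it acts on $H_\pi$ through $W_\pi$ for every $\pi\in\Pi_\m$.
By Lemma \ref{lem:hecke}, this action factors through $\cA\otimes_{\cT,\pi}\Qbar_p$.
As $\rho_\pi$ is irreducible, this algebra surjects onto $\End(\rho_\pi^{\otimes\Sigma})$.
It has dimension at most $4^d$, by (\ref{eqn:gram}) applied to elements of $\Gamma$ giving a basis of $\End(\rho_\pi^{\otimes\Sigma})$.
The surjection is therefore an isomorphism.
Since $\dim W_\pi=2^d$, we get $W_\pi\cong\rho_\pi^{\otimes\Sigma}$.

Finally, by Schur's lemma, any extension with the stated property induces the canonical action on $H_\pi$ for $\pi\in\Pi^\circ$.
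By Theorem \ref{thm:rigid}(2), it defines the same homomorphism $\Gamma\to\cE(K)^\times$ as ours.
Contractibility now follows from Corollary \ref{corr:coherent}.
\end{proof}

The next result contains Corollary \ref{corr:intro}.

\begin{corr}\label{corr:tensor}
Suppose that $\m$ is admissible and that $\rbar$ is absolutely irreducible.
Let $\rho:G_F\to\GL_2(\cT)$ be the representation with trace $t$.
For all $K$, $V$, and $i$, there is a $\cT$-module $M$ and a $\Gamma$-equivariant isomorphism
\[
H^i(X_K,V)_\m\cong\rho^{\otimes\Sigma}\otimes_\cT M,
\]
where $\Gamma$ acts trivially on $M$.
The subspace $H^i(X_K,V)[\m]$ is a direct sum of copies of $\rbar^{\otimes\Sigma}$, realized over the residue field of $\cT$.
\end{corr}
\begin{proof}
The representation $\rho$ exists by \cite[Theorem 2.22]{Che}, and it specializes to every $\rho_\pi$ with $\pi\in\Pi_\m$.
By Nakayama's lemma, $G_F$ spans $\mathrm{M}_2(\cT)$, so $\cA=\End_\cT(\rho^{\otimes\Sigma})$.
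The first claim is now Morita equivalence.
The subspace $H^i(X_K,V)[\m]$ is stable under $\cA$, which commutes with Hecke operators.
It is killed by the maximal ideal of $\cT$: if $x$ lies in that ideal, then the operators $x_m$ in the proof of Lemma \ref{lem:hecke} lie in $\m$ once $m$ and $S_m$ are large.
The second claim follows by Morita equivalence over the residue field.
\end{proof}

We end by proving Theorem \ref{thm:intro}.

\begin{corr}\label{corr:good}
Suppose that $p\geq5$ is unramified in $F$, that $B$ is split above $p$, and that $K=K^pK_p$ with $K_p$ maximal.
Then every eigensystem occurring in $H^*(X_K,\F_p)$ is admissible.
Hence $\RG(X_K,\Z_p)$ lifts canonically and Hecke equivariantly to $D^b(\Gamma,\Z_p)$, and $W_\pi\cong\rho_\pi^{\otimes\Sigma}$ as $\Gamma$-representations for every $\pi$ of level $K$.
\end{corr}
\begin{proof}
Let $\m$ be such an eigensystem.
By Theorem \ref{thm:rigid}(3) with $K'=K$ and $n=1$, there is a $\pi\in\Pi_\m$ which is unramified above $p$.
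Let $v|p$ have residue degree $f$.
By (\ref{factB}), $\rho_\pi|_{G_v}$ is crystalline with Hodge--Tate weights $0$ and $1$.
By \cite{FL}, the ratio of the two characters in $(\rbar|_{I_v})^{\mathrm{ss}}$ is $\omega_{2f}^{k}$, where $\omega_{2f}$ is a fundamental character of level $2f$ and $k=\sum_{i=0}^{2f-1}k_ip^i$ with $|k_i|\leq1$.
Since
\[
|k|\leq\frac{p^{2f}-1}{p-1}<\frac{p^{2f}-1}{2},
\]
this ratio does not have order two.
So if $\sigma\in I_v$ lifts a generator of tame inertia, then $\tr\rbar(\sigma)\neq0$.
On the other hand $\varepsilon(\sigma)=-1$, because $F(\zeta_p)/F$ is totally ramified at $v$.
Hence $\rbar\otimes\varepsilon\not\cong\rbar$.
The remaining claims follow by summing Theorem \ref{thm:main} over the finitely many eigensystems $\m$.
\end{proof}

\end{document}
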